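\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}

\newcommand{\one}{{\bf 1}}
\newcommand{\bbr}{{\mathbb R}}
\newcommand{\bbz}{{\mathbb Z}}
\newcommand{\bbl}{{\mathbb L}}
\newcommand{\bbg}{{\mathbb G}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\lr}{\leftrightarrow}
\def\E{{\rm E}}
\def\P{{\rm P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Long connections in Gaussian excursion sets]
{Asymptotic behaviour of long connections in Gaussian excursion sets}
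\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Gaussian field, excursion set, minima, percolation,
Ornstein--Zernike asymptotics, Bargmann--Fock field}

\begin{abstract}
We study the event that two distant points of $\bbr^d$, $d\ge2$, are
joined by a path on which a smooth isotropic Gaussian field stays above
a given level. For a class of fields that contains the Bargmann--Fock
field, and for every level above the percolation threshold, we prove
that at distance $r$ its probability is asymptotic to
$Cr^{-(d-1)/2}e^{-\kappa r}$. Given the event, the rescaled component
converges to a Brownian bridge, the minimum along the best path exceeds
the level by an asymptotically exponential amount of order $1/r$, and
the location of this minimum is asymptotically uniform.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Local features of the excursion set $\{X>u\}$ of a smooth Gaussian field
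can be computed with great accuracy; see \cite{AT} and \cite{AW}.
Whether two given points lie in the same component is not a local
feature, and much less is known about it. This problem was taken up by
\cite{AMS}, who found the logarithmic asymptotics of its probability as
$u\to\infty$. On the line the event says that the minimum over an
interval exceeds $u$, and \cite{CS} obtained its precise probability,
together with the limit laws of the path, the overshoot and the location
of the minimum. Later work in this direction includes \cite{WCS},
\cite{HN} and \cite{DHN}. These precise results concern the minimum over
a set that is given in advance. In two or more dimensions the field is
free to choose the connecting path.

Let $X$ be a smooth centered stationary Gaussian field on $\bbr^d$,
$d\ge2$, and put
\[
M_x:=\sup_{\gamma}\,\min_{y\in\gamma}X(y)\,,
\]
where $\gamma$ runs over the paths from $0$ to $x$. We call the
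components of $\{X>u\}$ \emph{clusters}, denote the cluster of $y$ by
$\cC(y)$, and write $0\lr x$ for the event
$\{x\in\cC(0)\}=\{M_x>u\}$. We ask the four questions of \cite{CS} for
this event, with the level fixed and $|x|\to\infty$. In this regime no
single path dominates, and there is no small parameter in which to
expand.

{\bf Question 1}. How does $G(x):=\P(0\lr x)$ decay, up to a factor
$1+o(1)$?

{\bf Question 2}. What does $\cC(0)$ look like when $0\lr x$?

{\bf Question 3}. By how much does $M_x$ exceed $u$ when $0\lr x$?

{\bf Question 4}. Where is the value $M_x$ attained when $0\lr x$?

Question 1 has so far been answered on the logarithmic scale.
Exponential decay at all levels above the percolation threshold was
proved in the plane by \cite{RV} and \cite{MV}, and in every dimension
by \cite{Sev}. For strongly correlated fields, \cite{MS} identified the
slower logarithmic rates. We know of no earlier result giving the power
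of $|x|$ in front of the exponential, or answering Questions 2--4, for a
smooth Gaussian field with $d\ge2$ at any level.

The natural guess is the Ornstein--Zernike law
$G(x)\sim C|x|^{-(d-1)/2}e^{-\kappa|x|}$. On lattices it was proved for
subcritical Bernoulli percolation by \cite{CCC} and \cite{CI}, and for
Ising and random cluster models by \cite{CIV03,CIV08}. Brownian bridge
limits appear in \cite{Kov} and \cite{CIV08}. For recent progress near
and above criticality see \cite{DM}, \cite{AK} and \cite{FH}. In these
models a configuration can be altered in a bounded region at a bounded
cost, and there is independence or a Markov property. A smooth Gaussian
field need have none of this. The Bargmann--Fock field, for instance, is
analytic, so that its values in a small ball determine every connection
in $\bbr^d$.

We prove the Ornstein--Zernike law at every level above the threshold,
and we answer Questions 2--4. The key is an \emph{exact} renewal
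structure. At certain points of a cluster, which we call cut points,
the white noise on one side does affect the field on the other side,
but too weakly to change the topology of the cluster there. Cut points
are shown to be frequent by a randomized shift of the noise. Several
ingredients are borrowed. The coarse graining and the use of cones follow
\cite{CI} and \cite{CIV08}. Cameron--Martin shifts replace local
modifications in \cite{Sev}. Stratified critical points are used to
control topological events in \cite{BMR}. Lemma \ref{l:baire} is a
variant of a lemma of Croft and \cite{King}.

Section \ref{sec:assume} lists the assumptions and Section
\ref{sec:prelim} collects tools. The theorems are stated in Section
\ref{sec:results}, illustrated in Section \ref{sec:examples} and proved
in Section \ref{sec:proofs}.

\section{Assumptions on the field $X$}\label{sec:assume}

Throughout, $d\ge2$ and $X=q*W$, where $W$ is white noise on $\bbr^d$
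and the kernel $q$ satisfies the following conditions.
\begin{itemize}
\item[A1.] $q$ is nonnegative, radial and not identically zero.
\item[A2.] $q$ is smooth, and
$|\partial^\alpha q(y)|\le C_\alpha(1+|y|)^{-\beta}$ for every
multi-index $\alpha$, where $\beta=1000d^3$.
\end{itemize}
No attempt has been made to reduce $\beta$. Multiplying the field and
the level by a constant, we assume in the proofs that $\int q=1$.

Let $u_c$ be the infimum of the levels $u$ for which $\{X\ge u\}$ almost
surely has no unbounded component. By Theorem 1.2 and Remark 1.3 of
\cite{Sev}, whose hypotheses follow from A1 and A2, we have
$0\le u_c<\infty$, with $u_c=0$ if $d=2$, and for each $u>u_c$ there is
$C$ such that
\begin{equation}\label{e:sharp}
\P\bigl({\rm diam}\,\cC(0)\ge r\bigr)\le Ce^{-r/C},\quad r>0\,.
\end{equation}
We fix $u>u_c$. The letter $C$ stands for positive finite constants that
may change from line to line. We write
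$y=(y_1,y_\perp)\in\bbr\times\bbr^{d-1}$ and $e_1=(1,0)$, and $B(y,r)$
is the closed Euclidean ball.

The covariance of $X$ is nonnegative. By \cite{Pitt} and approximation,
increasing events that are open for locally uniform convergence are
therefore positively correlated. We refer to this as the FKG inequality.

\begin{prop}\label{p:kappa}
The function $G$ is radial, positive and continuous. The limit
$\kappa:=-\lim_{|x|\to\infty}|x|^{-1}\log G(x)$ exists in $(0,\infty)$,
and $G(x)\le e^{-\kappa|x|}$ for all $x$.
\end{prop}

\begin{proof}
By the Cameron--Martin theorem, $X>u$ on any given ball with positive
probability, so $G$ is locally bounded away from zero. It is continuous
because $\P(X(x)=u)=0$. The FKG inequality gives $G(x+y)\ge G(x)G(y)$.
Now use Fekete's lemma and \eqref{e:sharp}.
\end{proof}

The next proposition gives a meaning to Question 4.

\begin{prop}\label{p:pass}
Let $x\ne0$. Almost surely on $\{0\lr x\}$, among $0$, $x$ and the
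critical points of $X$ there is exactly one point $T_x$ with
$X(T_x)=M_x$. It belongs to $\cC(0)$, and for every bounded smooth $f$,
\begin{equation}\label{e:deriv}
\frac{d}{d\tau}M_x(X+\tau f)\Big|_{\tau=0}=f(T_x)\,.
\end{equation}
\end{prop}

\begin{proof}
If $M_x<\min(X(0),X(x))$, then the bounded set $\cC(0)$ contains a
critical point with value $M_x$, since otherwise the gradient flow would
lift a nearly optimal path above $M_x$. The spectral density is positive
near the origin, so finite families of distinct derivatives of $X$ at
distinct points are nondegenerate. Hence, by Bulinskaya's lemma
\citep[Propositions 6.5 and 6.11]{AW}, almost surely all critical points
are nondegenerate, $0$ and $x$ are not critical, and $X$ takes distinct
values at all these points. This gives uniqueness. For small $\tau$, the
value $M_x(X+\tau f)$ is likewise taken at $0$, at $x$ or at a critical
point of $X+\tau f$ in $\cC(0)$. That point tends to $T_x$ by
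uniqueness. It equals $T_x$ if $T_x\in\{0,x\}$, and is $T_x+O(\tau)$
otherwise. In both cases
$M_x(X+\tau f)=X(T_x)+\tau f(T_x)+O(\tau^2)$.
\end{proof}

\section{Preliminary results}\label{sec:prelim}

We first cut the noise into independent parts. Let
$\bbl=(\bbz+\frac12)^d$, $Q=[-\frac12,\frac12]^d$ and $Q_c=c+Q$ for
$c\in\bbl$. The word \emph{cube} always refers to one of the $Q_c$,
which we identify with its centre. A \emph{face} is a closed face of a
cube, of any dimension from $0$ to $d$. Put
$W_c(f)=\int_{Q_c}f(y-c)W(dy)$. The embedding of the Sobolev space
$H^d(Q)$ into $L^2(Q)$ is Hilbert--Schmidt. Thus the $W_c$ are i.i.d.\
Gaussian elements of the dual of $H^d(Q)$, whose norm we denote by
$\|\cdot\|$, and $\P(\|W_c\|>t)\le Ce^{-t^2/C}$. Functions on $Q$ are
regarded as elements of this dual space by integration.

A \emph{configuration} is a family $w=(w_c)_{c\in\bbl}$ in the dual
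space with $\|w_c\|=O(|c|^d)$. It generates the field
\[
X_w(y)=\sum_{c\in\bbl}w_c\bigl(q(y-c-\cdot)\bigr)\,,
\]
and $X=X_W$. Let $\|f\|_b=\sum_{|\alpha|\le2}\max_{Q_b}|\partial^\alpha f|$.
By A2 there is $C_0$ such that the $c$th term of this series has
$\|\cdot\|_b$-norm at most
\begin{equation}\label{e:infl}
C_0\|w_c\|(1+|c-b|)^{-\beta}\,.
\end{equation}
A \emph{shift} is a configuration $s$ whose entries are polynomials, all
but finitely many of them zero. Write
$\langle w,s\rangle=\sum_cw_c(s_c)$ and $|s|_2^2=\sum_c\int_Qs_c^2$. The
Cameron--Martin formula reads
\begin{equation}\label{e:CM}
\P(W+s\in S)=\E\bigl[\one_S(W)\,e^{\langle W,s\rangle-|s|_2^2/2}\bigr]\,.
\end{equation}
By A1, $X_s\ge0$ if all $s_c\ge0$.

For a smooth function $f$ define
\[
Jf(y)=|f(y)-u|+\sum_{i=1}^d|\sin(\pi y_i)\,\partial_if(y)|\,.
\]
It vanishes where the restriction of $f$ to the interior of a face has a
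critical point with value $u$. On $Q_b$ we have $|Jf-Jg|\le\|f-g\|_b$.
The \emph{trace} of a set is the collection of faces that it meets. In
particular, the trace records the cubes met by the set and the points of
$\bbz^d$ contained in it.

\begin{lemma}\label{l:isotopy}
Let $f_0,f_1$ be smooth, let $f_t=(1-t)f_0+tf_1$, and let $\cK$ be a
union of cubes on which $Jf_t>0$ for all $t\in[0,1]$.

(i) There is a homeomorphism of $\cK$ that maps every face onto itself
and maps $\{f_0>u\}\cap\cK$ onto $\{f_1>u\}\cap\cK$.

(ii) Let $H$ be $\bbr^d$, $\{y_1\le0\}$ or $\{y_1\ge0\}$. Suppose that
$f_0(0)>u$ and that $\cK$ is the union of the cubes in $H$ which meet
the component of $0$ in $\{f_0>u\}\cap H$. Then this component has the
same trace as the component of $0$ in $\{f_1>u\}\cap H$.
\end{lemma}

\begin{proof}
Let $j_t=(f_t-u)^2+\sum_i\sin^2(\pi y_i)(\partial_if_t)^2$, which is
positive on $\cK$. The flow of
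$\dot y_i=-(f_1-f_0)\sin^2(\pi y_i)\,\partial_if_t/j_t$ preserves every
face. Along it,
$\frac d{dt}(f_t-u)=(f_1-f_0)(f_t-u)^2/j_t$, so $f_t-u$ keeps its sign.
This proves (i). In (ii), the image of the first component is the
component of $0$ in $\{f_1>u\}\cap\cK$, and it has the same trace. It
therefore meets no other cube of $H$, so it is a whole component of
$\{f_1>u\}\cap H$.
\end{proof}

Small values of $Jf$ can be removed by a random shift. Consider the
polynomials $\pi_\alpha(y)=\prod_i(y_i+\frac12)^{\alpha_i}$, which are
nonnegative on $Q$. For an integer $N_0$ put
$\zeta_c=\sum_{|\alpha|\le N_0}\zeta_{c,\alpha}\pi_\alpha$, where the
$\zeta_{c,\alpha}$ are uniform on $[1,2]$ and independent of each other
and of $W$. We write $\P_\zeta$ for their law.

\begin{lemma}\label{l:perturb}
There are $N_0$ and $C$ with the following property. Let
$\vep_c\in[0,1]$ vanish for all but finitely many $c$, and let
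$s_c=\vep_c\zeta_c$. Suppose that $\vep_c\ge\vep>0$ whenever
$|c-b|\le N_0$. Then $X_s\ge\vep/C$ on $Q_b$. Moreover, for every smooth
$f$ and $0<\theta\le1$,
\[
\P_\zeta\Bigl(\min_{Q_b}J(f\pm X_s)\le\theta^2\Bigr)
\le C\Bigl(\frac{1+\|f\|_b}{\vep}\Bigr)^{d+1}\theta\,.
\]
\end{lemma}

\begin{proof}
Let $f_{c,\alpha}\ge0$ be the field generated by $\pi_\alpha$ placed at
$c$. For each $y$ the vectors $(f_{c,\alpha}(y),\nabla f_{c,\alpha}(y))$
span $\bbr^{d+1}$. Indeed, if $(a_0,a)$ is orthogonal to all of them,
then $a_0q+a\cdot\nabla q\equiv0$, and the Fourier transform near the
origin shows that $(a_0,a)=0$. By compactness there is $N_0$ such that
the vectors with $|\alpha|\le N_0$ and $|c-b|\le N_0$ span at every
$y\in Q_b$. This gives the first claim. It also shows that, for
$g=f\pm X_s$ and $y\in Q_b$, every subvector of $(g(y),\nabla g(y))$ has
a density bounded by $C\vep^{-d-1}$.

Suppose that $Jg(y)\le\theta^2$, and let
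$I=\{i:|\partial_ig(y)|\le\theta\}$. The coordinates $y_i$, $i\notin I$,
are within $\theta$ of integers. Hence $y$ is within $C\theta$ of a
point $y'$ of a fixed grid of mesh $\theta$ on a face whose free
coordinates are $I$. At $y'$, the $|I|+1$ numbers $|g-u|$ and
$|\partial_ig|$, $i\in I$, are at most $C(1+\|f\|_b)\theta$. There are
at most $C\theta^{-|I|}$ such grid points, and a union bound finishes
the proof.
\end{proof}

The last tool takes us from integer distances to real ones.

\begin{lemma}\label{l:baire}
Let $\phi:(0,\infty)\to\bbr$ be continuous. Suppose that for each $a>0$
there is an integer $m\ge1$ such that $\phi(nma)$ has a finite limit as
$n\to\infty$ through the integers. Then $\phi(r)$ has a finite limit as
$r\to\infty$.
\end{lemma}

\begin{proof}
Fix $\vep>0$. The closed sets
$\{a:|\phi(nma)-\phi(n_0ma)|\le\vep\text{ for all }n\ge n_0\}$, indexed
by $(m,n_0)$, cover $(0,\infty)$. By Baire's theorem one of them
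contains an interval $I$, and we may assume that $\phi(n_0m\,\cdot)$
varies by at most $\vep$ on $I$. The set $\bigcup_{n\ge n_0}nmI$
contains a half-line, on which $\phi$ varies by at most $3\vep$.
\end{proof}

\section{The main results}\label{sec:results}

In all four theorems $d\ge2$, the kernel satisfies A1 and A2, $u>u_c$,
and $\kappa$ is the rate from Proposition \ref{p:kappa}. The first
theorem settles Question 1.

\begin{theorem}\label{t:OZ}
There is $C_*\in(0,\infty)$ such that
\[
\P(0\lr x)\sim C_*\,|x|^{-(d-1)/2}e^{-\kappa|x|}
\quad\text{as }|x|\to\infty\,.
\]
\end{theorem}

By isotropy we may take $x=re_1$ in the other questions. The answer to
Question 2 involves no new constant, because the diffusivity of the
cluster equals the correlation length $1/\kappa$.

\begin{theorem}\label{t:bridge}
Given $0\lr re_1$, the closure of
\[
\Bigl\{\bigl(y_1/r,\ \sqrt{\kappa/r}\;y_\perp\bigr):y\in\cC(0)\Bigr\}
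\]
converges in law as $r\to\infty$, in the Hausdorff metric, to the graph
of a standard $(d-1)$-dimensional Brownian bridge on $[0,1]$.
\end{theorem}

Questions 3 and 4 are answered by the next two theorems.

\begin{theorem}\label{t:over}
There is $\lambda\in(0,\infty)$ such that, for every $t\ge0$,
\[
\lim_{r\to\infty}\P\bigl(r(M_{re_1}-u)>t\,\big|\,0\lr re_1\bigr)
=e^{-\lambda t}\,.
\]
\end{theorem}

\begin{theorem}\label{t:loc}
Given $0\lr re_1$, the law of $T_{re_1}/r$ converges to the uniform law
on the segment $[0,e_1]$. The convergence is joint with that in Theorem
\ref{t:over}, and the two limits are independent.
\end{theorem}

\begin{remark}
The constants $\kappa$, $C_*$ and $\lambda$ depend on $q$ and $u$, and
we have no closed form for them. We make no claim of uniformity as
$u\downarrow u_c$ or $u\to\infty$.
\end{remark}

\section{Examples}\label{sec:examples}

\begin{ex}[The Bargmann--Fock field]
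The kernel $q(y)=(2/\pi)^{d/4}e^{-|y|^2}$ gives the covariance
$e^{-|x|^2/2}$. The restriction of this field to a line is the main
example of \cite{CS}. In the plane $u_c=0$, so for \emph{every} $u>0$,
\[
\P(0\lr x)\sim C_*|x|^{-1/2}e^{-\kappa|x|}\,.
\]
\cite{AMS} ask for the probability that two points known to lie in the
excursion set belong to the same component. In any dimension, and for
$u>u_c$, Theorem \ref{t:OZ} gives
\[
\P\bigl(0\lr x\,\big|\,X(0)>u,\,X(x)>u\bigr)\sim
\frac{C_*}{\P(X(0)>u)^2}\,|x|^{-(d-1)/2}e^{-\kappa|x|}\,.
\]
\end{ex}

\begin{ex}[Polynomially decaying correlations]
Let $q(y)=(1+|y|^2)^{-\gamma/2}$ with $\gamma\ge\beta$. The covariance
is of order $|x|^{-\gamma}$, so the field is not exponentially mixing,
and the correlation of $X(0)$ and $X(x)$ is far larger than $G(x)$. All
four theorems apply nonetheless. Some decay is needed: for the planar
field with covariance $(1+|x|^2)^{-\alpha/2}$, $0<\alpha\le1$,
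connection probabilities decay subexponentially \citep{MS}.
\end{ex}

\section{Proofs}\label{sec:proofs}

We first show that a long connection has many places near which the
cluster is confined to a cone (Proposition \ref{p:coarse}). We then
define cut points and show that they decouple the cluster (Proposition
\ref{p:swap}). Next we turn the former into the latter (Theorem
\ref{t:key}). The main results follow by renewal theory. We use the
exponents
\[
p=4d+9,\qquad k=40d^2,\qquad p_1=90d^2,\qquad p_2=200d^2\,.
\]
Three parameters are chosen, in this order: a small $\eta\le1/8$, a
large $K$ and a large integer $\Lambda$. While $K$ or $\Lambda$ is being
chosen, the constants $C$ do not depend on it.

Put $\delta=K^{-d}$. A point $z\in\bbz^d$ is \emph{quiet} if
$\|W_c\|\le K+|c-z|^d$ for all $c$. A sequence
$z^1,\dots,z^m\in\bbz^d$ with mutual distances at least $K$ is a
\emph{chain} if each set
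\[
U_i=\bigl\{y:|y-z^i|\le K,\ |y-z^j|\ge K+3\sqrt K\text{ for }j<i\bigr\}
\]
contains an \emph{arm} in $\{X>u-\delta\}$, that is, a path from
$B(z^i,\sqrt d)$ to $\partial B(z^i,K)$. The sequence is \emph{short} if
$|z^1|+\sum_i|z^{i+1}-z^i|\le300Km$. Let $\nu$ be the number of its
points that are not quiet.

\begin{lemma}\label{l:chain}
Let $\cA_n$ be the event that every short chain satisfies
$m+\nu<(1+4\eta)n/K$. If $K$ is large enough, then
$\P(\cA_n^c)\le e^{-(1+\eta)\kappa n}$ for all $n$.
\end{lemma}

\begin{proof}
By the FKG inequality and Proposition \ref{p:kappa}, an arm at $0$ in
$\{X>u\}$ has probability at most $CK^de^{-\kappa K}$. The same bound
holds for $\{X>u-3\delta\}$. Indeed, the shift
$s_c=6\delta\one(|c|\le2K)$ has $X_s\ge3\delta$ on $B(0,K)$, and
\eqref{e:CM} with H\"older's inequality gives
$\P(W+s\in S)\le\P(S)^{1-1/K}e^{K|s|_2^2/2}\le C\,\P(S)^{1-1/K}$.

Fix $z^1,\dots,z^m$ with mutual distances at least $K$. Let $X^i$ be the
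field generated by the $W_c$ with ${\rm dist}(c,U_i)\le\sqrt K$. These
fields are independent. If $z^i$ is quiet, then $|X-X^i|\le\delta$ on
$U_i$ by \eqref{e:infl}, and $z^i$ fails to be quiet with probability at
most $Ce^{-K^2/C}$. So $U_i$ contains an arm in $\{X^i>u-2\delta\}$ with
probability at most $CK^de^{-\kappa K}$. In a chain this happens for
every quiet $z^i$.

Let $\nu_c$ be the number of $i$ with $\|W_c\|>K+|c-z^i|^d$. The $\nu_c$
are independent and $\nu\le\sum_c\nu_c$. Since the points are separated,
$\nu_c\le C\|W_c\|/K$. With $t=2\kappa/\eta$ we get
$e^{tK\nu_c}\le1+\nu_ce^{Ct\|W_c\|}$, and hence
\[
\E e^{tK\nu}\le\exp\Bigl(m\sum_c
\E\bigl[e^{Ct\|W_c\|};\|W_c\|>K+|c|^d\bigr]\Bigr)\le2^m
\]
for large $K$. We sum over the set $I$ of indices that are not quiet and
use $\P(S\cap S')\le\P(S)^{1-\eta}\P(S')^\eta$:
\begin{align*}
\E\bigl[e^{\kappa K\nu};\text{chain}\bigr]
&\le\sum_Ie^{\kappa K|I|}
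\bigl(CK^de^{-\kappa K}\bigr)^{(1-\eta)(m-|I|)}
\bigl(2^me^{-tK|I|}\bigr)^\eta\\
&\le\bigl(CK^de^{-(1-\eta)\kappa K}\bigr)^m\,.
\end{align*}
There are at most
$e^{300m}(\sum_{v\in\bbz^d}e^{-|v|/K})^m\le(CK^d)^m$ short sequences of
$m$ points. For large $K$, therefore, the sum of
$e^{(1-2\eta)\kappa K(m+\nu)}$ over all short chains has expectation at
most $1$. As $(1-2\eta)(1+4\eta)\ge1+\eta$, Markov's inequality gives
the claim.
\end{proof}

Call $z$ \emph{leaky} if some path in $\{X>u-\delta\}$ stays in the set
$z+\{v:|v_\perp|\ge200K+|v_1|\}$, starts at a point $y$, and reaches
distance $|y-z|/40$ from $y$. A \emph{candidate} is a point $z\in\bbz^d$
that is quiet, is not leaky, and satisfies $n/3\le z_1\le2n/3$ and
$|z_\perp|\le z_1$.

\begin{prop}\label{p:coarse}
We can fix $\eta$ and $K$ so that Lemma \ref{l:chain} applies and, for
large $n$, the following hold on $\cA_n$.

(i) No path in $\{X>u-\delta\}$ joins $B(0,3n)$ to the complement of
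$B(0,9n)$.

(ii) If $0\lr x$ and $x_1=n$, then there are at least $n/(4K)$
candidates.
\end{prop}

\begin{proof}
Take $K$ so large that $K':=K+4\sqrt K\le(1+\eta)K$. A path in
$\{X>u-\delta\}$ from $y$ to $y'$ produces a chain as follows. Let $z^1$
be a lattice point nearest to $y$. If $y'\in B(z^i,K+3\sqrt K)$, stop.
Otherwise let $z^{i+1}$ be a lattice point nearest to the last point of
the path in this ball. If we stop at $z^{m+1}$, then $z^1,\dots,z^m$ is
a chain, all steps have length at most $K'$, and $m\ge|y-y'|/K'-2$. A
path as in (i) would give a short chain with $m\ge5n/K$, which proves
(i).

For (ii), apply the construction to a path from $z^1=0$ to $x$, put
$z^{m+2}=x$, and call the resulting sequence the trunk. Since
$m\ge(1-2\eta)n/K$, we have $\nu\le6\eta n/K$. The numbers
$a_i=1-(z^{i+1}_1-z^i_1)/K'$ are nonnegative, with sum
$m+1-n/K'\le6\eta n/K$. Call $i\le m$ \emph{straight} if, for every
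$j\ne i$, their average over the steps between $z^i$ and $z^j$ is at
most $1/4$. By the maximal inequality, at most $48\eta n/K$ indices are
not straight. For straight $i$ and all $j$,
\[
|z^j_1-z^i_1|\ge\tfrac34K'|j-i|\ge\tfrac34|z^j-z^i|\,,
\]
so the trunk lies in $z^i+\{|v_\perp|\le|v_1|\}$.

For each straight $i$ with $z^i$ leaky, choose a path as in the
definition, put $r_i=|y-z^i|\ge200K$, and stop the path when it first
reaches distance $r_i/40$ from $y$. It produces a chain of
$m_i\ge r_i/(100K)$ points. They lie in $B(z^i,1.1r_i)$, at distance at
least $100K$ from the trunk. By Vitali's lemma there is a set $I$ of
these indices such that the intervals $[z_1^i-2r_i,z_1^i+2r_i]$,
$i\in I$, are disjoint, and their threefold enlargements cover all the
other intervals. Append the chains with $i\in I$ to $z^1,\dots,z^m$, in
increasing order of $i$. The groups are at least $100K$ apart, so the
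result is a chain. It is short, its length being at most
$3K'm+\sum_{i\in I}(K'm_i+2.2r_i)$. Thus
$\sum_{i\in I}m_i\le6\eta n/K$. The first coordinates of straight points
are at least $3K/4$ apart, so the number of straight leaky points is at
most $17\sum_{i\in I}r_i/K\le10200\,\eta n/K$.

At least $n/(3K')-1$ points of the trunk have first coordinate in
$[n/3,2n/3]$. With $\eta=10^{-6}$, at least $n/(4K)$ of them are quiet,
straight and not leaky. These are candidates.
\end{proof}

We turn to cut points. Let
\[
\omega(r)=C_0\sum_{v\in\bbz^d,\,|v|>r}|v|^{p-\beta}\le Cr^{p+d-\beta}\,.
\]
In a configuration $w$, the cube $b$ is \emph{$r$-tame} if
$\|w_c\|\le|c-b|^p$ whenever $|c-b|>r$. It is \emph{$r$-stable} if the
field $f$ generated by $(w_c)_{|c-b|\le r}$ satisfies $Jf>\omega(r)$ on
$Q_b$. For an $r$-tame cube $b$, \eqref{e:infl} gives two implications:
\begin{align}
b\text{ is $r$-stable}\ &\Longrightarrow\
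b\text{ is $r'$-stable for all }r'\ge r,\text{ and }JX_w>0\text{ on }Q_b;
\label{e:up}\\
JX_w>2\omega(r)\text{ on }Q_b\ &\Longrightarrow\ b\text{ is $r$-stable}.
\label{e:down}
\end{align}
Put $\Gamma=10\Lambda$, $D=\Lambda^3$, $A=\Lambda^{4d+1}$,
$A'=\Lambda^{4d+8}$, and
\[
\cV=\{v:|v_\perp|\le\Gamma|v_1|\},\qquad
|v|_*=2\Gamma|v_1|+|v_\perp|\,.
\]
Near a cut point the field will be close to a multiple of
\[
\Pi(y)=6(\Lambda^2+y_1^2)+\tfrac12-|y_\perp|^2\,.
\]
Since $q$ is radial, $q*\Pi=\Pi+a_q$, where the constant $a_q$ does not
depend on $\Lambda$. Define the shift $h$ by
$h_c=A(\Pi(c+\cdot)-a_q)\one(|c|\le D)$. For large $\Lambda$ we have
$\|h_c\|\le\max_Q|h_c|\le A'$.

We call $z\in\bbz^d$ a \emph{cut point} of $w$ if the following three
conditions hold, clusters being taken for $X_w$.
\begin{itemize}
\item[C1.] $\|w_c-h_{c-z}\|\le|c-z|_*^d+A'\one(|c_1-z_1|>D)$ for all $c$.
\item[C2.] Every cube $b$ that meets $\cC(z)$ satisfies $b-z\in\cV$.
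\item[C3.] Every such cube with $|b_1-z_1|>\Lambda$ is
$|b_1-z_1|$-stable.
\end{itemize}
Since $|b_1-z_1|$ is a half-integer, it never equals $\Lambda$. The
stability required of $b$ in C3 involves only cubes on the same side of
the hyperplane $\{y_1=z_1\}$ as $b$. The definition is invariant under
lattice translations, sign changes of coordinates, and permutations of
the last $d-1$ coordinates. Let $\Delta$ be the intersection of
$\{y_1=0\}$ with the union of the cubes $b\in\cV$.

\begin{lemma}\label{l:C1}
Let $\Lambda$ be large. Suppose that C1 holds at $z$, that
$b\in z+\cV$, and let $r=|b_1-z_1|$.

(i) If $r<\Lambda$, then $JX_w\ge1$ on $Q_b$.

(ii) If $r>\Lambda$, then $b$ is $r$-tame and $\|X_w\|_b\le r^p$.

(iii) The set $\{X_w>u\}\cap(z+\Delta)$ is connected and contains $z$.

(iv) Suppose that $r<\Lambda$ or that $b$ is $r$-stable. Then $JX_w>0$
on $Q_b$. If, moreover, C1 holds at $z'$, $b\in z'+\cV$ and
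$r':=|b_1-z_1'|\ge\max(r,\Lambda)$, then $b$ is $r'$-stable.

(v) Two distinct cut points $z,z'$ in the same cluster satisfy
$|z_1-z_1'|>D$.
\end{lemma}

\begin{proof}
Take $z=0$. If $v$ is a lattice point nearest to $y$, then
$|y_i^2-v_i^2|\le3|y_i||y_i-v_i|\le2|y_i\sin(\pi y_i)|$. Hence
$|\Pi(y)-\Pi(v)|\le\sum_i|\sin(\pi y_i)\partial_i\Pi(y)|$. As
$\Pi(v)\in\bbz+\frac12$, it follows that $J(u+A\Pi)\ge A/2$ everywhere.
If $r<\Lambda$, then $|b|_*\le30\Lambda^2$, and \eqref{e:infl} gives
\[
\|X_{w-h}\|_b\le C\Lambda^{2d}+CA'D^{d-\beta},\qquad
\|X_h-A\Pi\|_b\le CAD^{d+2-\beta}\,.
\]
So $\|X_w-u-A\Pi\|_b\le A/4$, and $J\ge A/4$ on $Q_b$ for every convex
combination of $X_w$ and $u+A\Pi$. This proves (i). It also proves
(iii), by Lemma \ref{l:isotopy}(i), because $\{\Pi>0\}\cap\Delta$ is a
$(d-1)$-dimensional ball centered at $0$.

If $r>\Lambda$, then
$|c|_*\le3\Gamma(r+|c-b|)\le60\max(r,|c-b|)^2$. Hence
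$\|w_c\|\le C\max(r,|c-b|)^{p-1}$ for all $c$, which gives (ii). Part
(iv) follows from (ii) and \eqref{e:up} if $r>\Lambda$. If $r<\Lambda$,
it follows from (i), from (ii) applied at $z'$, and from \eqref{e:down}.

For (v), suppose that $0\le z_1'\le D$, and let
$c=z'-(\frac12,\dots,\frac12)$. Then $|c_1|\le D$ and $c\in\cV$, so C1
at the two points gives
$\|h_c-h_{c-z'}\|\le2(3\Gamma D)^d\le C\Lambda^{4d}$. But
$(h_c-h_{c-z'})/A$ is a polynomial of degree at most two in which some
nonconstant monomial has a coefficient of modulus at least one. Its norm
is therefore at least $1/C$, a contradiction for large $\Lambda$.
\end{proof}

The \emph{left record} at a cut point $z$ consists of the faces in
$\{y_1\le z_1\}$ that meet $\cC(z)$, together with the cut points
$z'\in\cC(z)$ with $z_1'<z_1$. The \emph{right record} is defined
symmetrically. The next result takes the place of a Markov property.

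\begin{prop}\label{p:swap}
Let $z$ be a cut point of both $w$ and $w'$. Let $w''_c=w_c$ for
$c_1<z_1$ and $w_c''=w_c'$ for $c_1>z_1$. Then $z$ is a cut point of
$w''$, with the left record of $w$ and the right record of $w'$.
\end{prop}

\begin{proof}
Take $z=0$. For $w$, condition C2 and Lemma \ref{l:C1}(iii) show that
$\cC(0)\cap\{y_1=0\}$ is connected. So $\cC(0)\cap\{y_1\le0\}$ is the
component of $0$ in $\{X_w>u\}\cap\{y_1\le0\}$. Condition C1 holds for
every convex combination of $w$ and $w''$, and these all agree on the
left. By Lemma \ref{l:C1}(iv), their fields have $J>0$ on each left cube
met by this component. By Lemma \ref{l:isotopy}(ii), the corresponding
component for $w''$ has the same trace. The same holds on the right,
with $w'$ in place of $w$. Each of the two components for $w''$ thus
meets the hyperplane only in $\Delta$, and hence in exactly the
connected set $\{X_{w''}>u\}\cap\Delta$. Their union is therefore the
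whole cluster of $0$. This proves the claim about faces, and also C2 and
C3 for $w''$.

Now let $z'\in\cC(0)$ be a cut point of $w$ with $z_1'<0$. We show that
it is a cut point of $w''$; we already know that it stays in the
cluster. We have $z_1'<-D$. The $2^d$ cubes containing $0$ belong to
$z'+\cV$, so $-z'\in\cV$ by convexity. If $c_1>0$, then $h_{c-z'}=0$,
$c_1-z_1'>D$, and C1 at $0$ gives
\[
\|w_c''\|\le|c|_*^d+A'\le|c-z'|_*^d+A'\,.
\]
The left entries are unchanged, so C1 holds at $z'$. So does C2, since
$\cV\cap\{v_1>0\}\subset z'+\cV$. For C3, let $b$ meet the cluster, with
$r'=|b_1-z_1'|>\Lambda$. If $r'\le|b_1|$, then $b$ and all cubes within
distance $r'$ of it are on the left, and stability is inherited from
$w$. If $r'>|b_1|$, use Lemma \ref{l:C1}(iv).

Applying this to the pair $(w'',w)$ in place of $(w,w')$ shows that
$w''$ has no additional cut points on the left. The right side is
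symmetric.
\end{proof}

We next show that a connection is rarely close to degenerate. It is
essential that the bound is relative to $G(x)$. Let $\cR_n$ be the set
of $w$ such that
\begin{equation}\label{e:R1}
\|w_c\|\le n\ \text{ for }|c|\le n^2,\qquad
\|w_c\|\le|c|\ \text{ for }|c|>n^2\,,
\end{equation}
and $JX_w>n^{-p_1}$ on all cubes with $|b|\le10n$.

\begin{lemma}\label{l:regular}
For large $n$ and all $x$,
$\P(0\lr x,\ \cR_n^c)\le Cn^{-k}G(x)+Ce^{-n^2/C}$.
\end{lemma}

\begin{proof}
The last term accounts for the failure of \eqref{e:R1}. Let $S$ be the
event that $0\lr x$ and \eqref{e:R1} hold but $\cR_n$ does not. Put
$s_c=n^{-d-1}\zeta_c\one(|c|\le11n)$. If $W-s\in S$, then $0\lr x$ for
$W$, because $X_s\ge0$. In that case we also have
$\langle W,s\rangle\le C$ and $\|X\|_b\le Cn$ for $|b|\le10n$. By
\eqref{e:CM}, $\P(S)\le C\,\P(W-s\in S)$ for every $\zeta$. Average over
$\zeta$ with $W$ fixed, and apply Lemma \ref{l:perturb} to each cube.
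This gives
\[
\P(S)\le Cn^d\,n^{(d+2)(d+1)}\,n^{-p_1/2}\,G(x)\le Cn^{-k}G(x)\,.\qedhere
\]
\end{proof}

Let $L=\sqrt n$, and let $N(w)$ be the number of cut points
$z\in\cC(0)$ with $n/3\le z_1\le2n/3$. We create a cut point at a
candidate $z$ by adding the shift
\[
s^{z,\zeta}_c=h_{c-z}+(\Lambda+|c-z|)^{-p_2}\,\zeta_c\,\one(|c-z|\le L)\,.
\]

\begin{lemma}\label{l:surgery}
We can fix $\Lambda$ so that the following holds for large $n$. Let
$x\in\bbz^d$ with $x_1=n$. Let $w\in\cA_n\cap\cR_n$ satisfy $0\lr x$,
and let $z$ be a candidate of $w$. Then, with $\P_\zeta$-probability at
least $1/2$, the configuration $w'=w+s^{z,\zeta}$ satisfies $0\lr x$,
has $z$ as a cut point in the cluster of $0$, and has
$N(w')\le N(w)+7L$.
\end{lemma}

\begin{proof}
Write $\cC$ and $\cC'$ for the clusters of $0$ in $w$ and $w'$. Let
$f=X_{w'}-X_w=X_h(\cdot-z)+g$, where $g\ge0$ is the random part.

\emph{Step 1: the sign of $f$.} Let $\rho(y)=(\Lambda^2+y_1^2)^{1/2}$
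and $V_a=\{y:|y_\perp|\le a\rho(y)\}$. If $y\in V_2$, then $\Pi-a_q\ge0$
on $B(y,\rho(y)/10)$, so $X_h(y)\ge-CA'(\Lambda+|y|)^{d-\beta}$. If
$|y_\perp|\ge3\rho(y)$, then $\Pi-a_q\le0$ on $B(y,\Lambda/10)$, so
$X_h(y)\le CA'\Lambda^{d-\beta}$. By \eqref{e:infl},
$\|g\|_b\le C(\Lambda+|b-z|)^{-p_2}$ for all $b$. By Lemma
\ref{l:perturb}, $g\ge(\Lambda+|b-z|)^{-p_2}/C$ on $Q_b$ if $|b-z|<L/2$.
Taking first $\Lambda$ and then $n$ large, we obtain
\begin{gather}
\|f\|_b\le\tfrac12n^{-p_1}\quad\text{if }|b-z|\ge L/2\,,\label{e:far}\\
f\ge-\tfrac12n^{-p_1}\ \text{ on }z+V_2,\qquad
f\le\delta\ \text{ outside }z+V_3\,.\label{e:sign}
\end{gather}

\emph{Step 2: the two clusters.} Let $\frac32\le a\le3$ and
$\Lambda\ge200K$. Consider a path from $V_a$ to the complement of
$V_{a+1/2}$, and let $y$ be its last point in $V_a$. From then on it
stays in $\{|v_\perp|\ge200K+|v_1|\}$. It also reaches distance
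$\rho(y)/8\ge|y|/32$ from $y$, because
$|v_\perp|-(a+\frac12)\rho(v)$ is $4$-Lipschitz. Now $0\in z+V_{3/2}$
and $z$ is not leaky. Using $a=3/2$, and then $a=3$ together with
\eqref{e:sign}, we get
\[
\cC\subset z+V_2,\qquad\cC'\subset z+V_{7/2}\,.
\]
Since $|z|\le n$, both clusters lie in $B(0,9n)$, by \eqref{e:far} and
Proposition \ref{p:coarse}(i). As $w\in\cR_n$, Lemma \ref{l:isotopy}(ii)
shows that the component of $0$ in $\{X_w>u+\frac12n^{-p_1}\}$ has the
same trace as $\cC$. By \eqref{e:sign} this component is contained in
$\cC'$. Thus
\begin{equation}\label{e:trace}
\text{the trace of $\cC$ is contained in the trace of $\cC'$,}
\end{equation}
and in particular $x\in\cC'$.

\emph{Step 3: $z$ becomes a cut point.} Since $z$ is quiet and
$K+|v|^d+1\le|v|_*^d$ for $v\in\bbl$, C1 holds at $z$ for $w'$. Every
cube meeting $z+V_{7/2}$ belongs to $z+\cV$. So $\cC'$ crosses
$\{y_1=z_1\}$ inside $z+\Delta$, and $z\in\cC'$ by Lemma
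\ref{l:C1}(iii). This gives C2.

For C3, let $b$ be a cube that meets $z+V_{7/2}$, with $|b|\le10n$ and
$r=|b_1-z_1|>\Lambda$. Then $|b-z|\le10r$. By \eqref{e:down} and Lemma
\ref{l:C1}(ii), it suffices to have $JX_{w'}>2\omega(r)$ on every such
cube. If $|b-z|\ge L/2$, this follows from $\cR_n$ and \eqref{e:far},
because $\omega(L/20)=o(n^{-p_1})$. If $|b-z|<L/2$, Lemmas
\ref{l:perturb} and \ref{l:C1}(ii) bound the probability of failure by
\[
Cr^{(p+p_2)(d+1)}\omega(r)^{1/2}\le Cr^{-d-1}\,.
\]
The sum over all these cubes is at most $C/\Lambda\le1/2$.

\emph{Step 4: no cut points are created far from $z$.} Let
$z'\in\cC'$ be a cut point of $w'$ with $n/3\le z_1'\le2n/3$ and
$|z_1'-z_1|>3L$. We show that it is a cut point of $w$ lying in $\cC$.
If $w_c\ne w_c'$, then $|c_1-z_1'|>2L$, so $h_{c-z'}=0$ and
$\|w_c\|\le n\le|c-z'|_*^d$. Thus C1 holds at $z'$ for $w$. By
\eqref{e:trace}, the cubes meeting $\cC$ belong to $z'+\cV$. As in Step
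3, it follows that $z'\in\cC$ and that C2 holds. Let $b$ meet $\cC$,
with $r=|b_1-z_1'|>\Lambda$. If $r\le L$, then $w=w'$ within distance
$r$ of $b$, and $b$ is $r$-stable because it meets $\cC'$. If $r>L$, it
is $r$-stable by $\cR_n$, Lemma \ref{l:C1}(ii) and \eqref{e:down}. This
proves C3. Finally, by Lemma \ref{l:C1}(v), $\cC'$ has at most $7L$ cut
points with $|z_1'-z_1|\le3L$.
\end{proof}

All parameters are now fixed. The following estimate is the core of the
proof.

\begin{theorem}\label{t:key}
For all $x\in\bbz^d$ with $x_1=n\ge1$,
\[
\P(0\lr x,\ N=0)\le Cn^{-k}G(x)+Ce^{-(1+\eta)\kappa n}\,.
\]
\end{theorem}

\begin{proof}
We may assume that $n$ is large. Let $\cE_j=\{0\lr x,\ N\le7jL\}$. Let
$S_{z,\zeta}$ be the set of $w\in\cE_j\cap\cA_n\cap\cR_n$ for which $z$
is a candidate and $w+s^{z,\zeta}$ has the properties in Lemma
\ref{l:surgery}. On this set $z$ is quiet, so
$|\langle w,s^{z,\zeta}\rangle|+|s^{z,\zeta}|_2^2\le C$. By
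\eqref{e:CM},
\[
\P(S_{z,\zeta})\le C\,\P\bigl(W-s^{z,\zeta}\in S_{z,\zeta}\bigr)
\le C\,\P\bigl(\cE_{j+1},\ z\text{ is counted in }N\bigr)\,.
\]
Average over $\zeta$ and sum over $z$. By Proposition
\ref{p:coarse}(ii) and Lemma \ref{l:surgery},
\[
\frac n{8K}\,\P(\cE_j\cap\cA_n\cap\cR_n)\le C(j+1)L\,\P(\cE_{j+1})\,.
\]
Lemmas \ref{l:chain} and \ref{l:regular} now give
\[
\P(\cE_j)\le Cn^{-k}G(x)+Ce^{-(1+\eta)\kappa n}
+C(j+1)n^{-1/2}\,\P(\cE_{j+1})\,.
\]
Use this for $j=0,\dots,2k-1$, and note that $\P(\cE_{2k})\le G(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:OZ}]
\emph{Step 1: the renewal equation.} By Theorem \ref{t:key} and the
definition of $\kappa$, the origin is a cut point with positive
probability. For $v\in\bbz^d$ with $v_1\ge1$, let $S_v$ be the event
that $0\lr v$ and that $\cC(0)$ has no cut point $z$ with $0<z_1<v_1$.
Put $\Psi(v)=e^{\kappa v_1}\P(S_v)$.

By Proposition \ref{p:swap}, if an event requires $z$ to be a cut point
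and imposes separate conditions on the two records, then it is the
product of a set of left configurations and a set of right
configurations. We use three such factors. Let $\Omega_v$ be the factor,
in the slab $0<c_1<v_1$, of the event that $S_v$ holds and that $0$ and
$v$ are cut points. Let $\Omega_v^-$ be the factor in $c_1<v_1$ of the
event that $S_v$ holds and $v$ is a cut point. Let $\Omega_v^+$ be the
factor in $c_1>0$ of the event that $S_v$ holds and $0$ is a cut point.
In each case the remaining factors are those of the event that a given
point is a cut point. Hence the functions
\[
F(v)=e^{\kappa v_1}\P(\Omega_v),\qquad
F^\pm(v)=e^{\kappa v_1}\P(\Omega_v^\pm)\,,
\]
extended by zero to $v_1\le0$, are at most $C\Psi(v)$.

Let $x\in\bbz^d$ with $x_1=n\ge1$. Consider the event that $0\lr x$ and
that the cut points of $\cC(0)$ with first coordinate in $(0,n)$ are
exactly $z^0,\dots,z^j$, from left to right. Applying Proposition
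\ref{p:swap} at each $z^i$, we see that this event is the product of
translates of
\begin{equation}\label{e:product}
\Omega^-_{z^0},\ \Omega_{z^1-z^0},\ \dots,\ \Omega_{z^j-z^{j-1}},\
\Omega^+_{x-z^j}\,.
\end{equation}
With $U=\sum_{j\ge0}F^{*j}$, it follows that
\begin{equation}\label{e:renewal}
e^{\kappa n}G(x)=\Psi(x)+(F^-*U*F^+)(x)\,.
\end{equation}
Requiring $0$ and $x$ to be cut points gives, in the same way,
$U(x)\le Ce^{\kappa n}G(x)$. Neither $F^-$ nor $F^+$ vanishes
identically, since otherwise Theorem \ref{t:key} would give
$G(ne_1)\le Ce^{-(1+\eta)\kappa n}$.

\emph{Step 2: $F$ is a probability distribution.} Let $g_n$, $\psi_n$,
$f_n$ and $f_n^\pm$ be the sums of $e^{\kappa n}G$, $\Psi$, $F$ and
$F^\pm$ over $\{v\in\bbz^d:v_1=n\}$, for $n\ge1$. By Proposition
\ref{p:kappa}, $g_n^{1/n}\to1$. We use Theorem \ref{t:key} if
$|v|\le2v_1$, and the bound $\Psi(v)\le e^{-\kappa|v|/2}$ otherwise.
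This gives
\begin{equation}\label{e:tails}
\Psi(v)\le C|v|^{-k},\qquad
\psi_n+f_n+f_n^-+f_n^+\le Cn^{-k}g_n+Ce^{-n/C}\,.
\end{equation}
Denote the generating functions by $g(t)$, $\psi(t)$, $f(t)$ and
$f^\pm(t)$. The last four are finite at $t=1$, and
$g=\psi+f^-f^+\sum_{j\ge0}f^j$. As $g(t)<\infty$ for $t<1$, we have
$f(1)\le1$.

Suppose that $f(1)=1-2\vep<1$, and put
\[
H=\psi(1)+\vep+(f^-(1)+\vep)(f^+(1)+\vep)/\vep\,.
\]
A superscript $[m]$ denotes truncation at degree $m$. There is $t_0>1$,
independent of $m$, with the following property: if $0\le t\le t_0$ and
$g^{[m]}(t)\le2H$, then $a^{[m]}(t)\le a(1)+\vep$ for
$a=\psi,f,f^\pm$. Indeed, by \eqref{e:tails}, for $t_0$ near $1$ the
terms of degree above $n_0$ contribute at most
$CHn_0^{-k}+Ce^{-n_0/C}$. So we choose $n_0$ large, and then $t_0$ still
closer to $1$. For such $t$ the renewal equation gives
$g^{[m]}(t)\le H$. Since $g^{[m]}$ is continuous and vanishes at $0$, it
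follows that $g^{[m]}(t_0)\le H$ for every $m$. This contradicts
$g_n^{1/n}\to1$. Hence $f(1)=1$.

\emph{Step 3: a local renewal theorem.} Put $\mu=\sum_vv_1F(v)$ and
$\sigma^2=\mu^{-1}\sum_vv_2^2F(v)$. A walk with step law $F$ visits each
hyperplane $\{x_1=n\}$ at most once, so $g_n\le C$. By the FKG
inequality, $G(x)\ge G(ne_1)/C$ if $x_1=n$ and $|x_\perp|\le\sqrt n$.
Therefore $U(ne_1)\le Ce^{\kappa n}G(ne_1)\le Cn^{-(d-1)/2}$. If
$\sigma$ were zero, $U(ne_1)$ would be a renewal sequence with finite
mean, and would not tend to zero. So $\sigma>0$. By symmetry, the group
$\bbg$ generated by the support of $F$ has full rank.

Let $\tilde F=(F+\delta_0)/2$, so that
$U=\frac12\sum_{j\ge0}\tilde F^{*j}$. This law has mean $\mu e_1/2$, a
nonsingular diagonal covariance matrix, and a support that contains $0$
and generates $\bbg$. Let $\gamma$ be the centered normal density with
this covariance. The local limit theorem \citep[Theorem 22.1]{BR} states
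that, with $y=(x-j\mu e_1/2)/\sqrt j$,
\[
\sup_{x\in\bbg}\,(1+|y|^2)\,
\bigl|j^{d/2}\tilde F^{*j}(x)-[\bbz^d:\bbg]\,\gamma(y)\bigr|\to0
\quad\text{as }j\to\infty\,.
\]
We sum this over $n/\mu\le j\le4n/\mu$. The other $j$ contribute
$O(n^{-d})$, by Markov's inequality with the moment of order $2d+2$.
Thus, for some $C_1>0$ and uniformly over $x\in\bbg$ with $x_1=n$,
\begin{equation}\label{e:U}
U(x)=C_1n^{-(d-1)/2}\bigl(e^{-|x_\perp|^2/(2\sigma^2n)}+o(1)\bigr)\,.
\end{equation}
In \eqref{e:renewal}, the terms in which the argument of $F^-$ or $F^+$
has length above $n^{1/4}$ contribute $O(n^{-d})$, by \eqref{e:tails}.
Hence, uniformly over $x\in\bbz^d$ with $x_1=n$,
\begin{equation}\label{e:local}
n^{(d-1)/2}e^{\kappa n}G(x)
=\vartheta(x)\,e^{-|x_\perp|^2/(2\sigma^2n)}+o(1)\,,
\end{equation}
where $\vartheta(x)=C_1\sum_{v+v'\in x+\bbg}F^-(v)F^+(v')$ is
$\bbg$-periodic and not identically zero.

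\emph{Step 4: removing the lattice.} Let
$\phi(r)=r^{(d-1)/2}e^{\kappa r}G(re_1)$, and choose an integer
$m_0\ge1$ with $m_0e_1\in\bbg$. By \eqref{e:local}, $\phi(nm_0)$
converges. For each $a>0$, the field $X(a\,\cdot)$ also satisfies our
assumptions. So Lemma \ref{l:baire} applies, and $\phi(r)\to C_*$ for
some $C_*\in[0,\infty)$. By isotropy, when $x_\perp=O(\sqrt n)$ the left
side of \eqref{e:local} equals $C_*e^{-\kappa|x_\perp|^2/(2n)}+o(1)$.
Compare the two expressions on a coset of $\bbg$ on which $\vartheta>0$.
This gives $C_*>0$ and
\begin{equation}\label{e:sigma}
\sigma^2=1/\kappa\,,
\end{equation}
and the proof is complete.
\end{proof}

It suffices to prove the remaining theorems for $x=ne_1$ with
$n\to\infty$ through multiples of $m_0$. To see this, take a bounded
continuous function of the rescaled cluster, overshoot and location. Its
expectation given $0\lr re_1$ is continuous in $r$; for the location
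this follows from the uniqueness in Proposition \ref{p:pass}. Now apply
Lemma \ref{l:baire} as in Step 4. From here on $x=ne_1$ is of this form,
$\cE=\{0\lr x\}$, and $\P_n$ and $\E_n$ denote probability and
expectation given $\cE$.

The cut points $z^0,\dots,z^j$ in \eqref{e:product} divide $\bbl$ into
$j+2$ \emph{slabs}. The \emph{piece} of a slab is the set of its cubes
that meet $\cC(0)$. By Proposition \ref{p:swap}, given the cut points,
the piece is a function of the noise in its slab. Let
$\ell=n^{1/(4d)}$. Let $\cG\subset\cE$ be the event that there is at
least one such cut point, that every piece has diameter at most $\ell$,
and that all pieces lie in $B(0,10n)$.

\begin{lemma}\label{l:walk}
(i) $\P_n(\cG^c)\le Cn^{-3d}$.

(ii) Consider the free walk, in which $z^0$ has law $F^-/f^-(1)$, the
steps are i.i.d.\ with law $F$, and a step $v$ carries noise with law
$\P(\,\cdot\,|\,\Omega_v)$. Fix $0<t<1$ and let $\tau$ be the first $i$
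with $z^i_1\ge tn$. On $\{z_1^\tau\le tn+\ell+1\}$, an event that
contains $\cG$, the $\P_n$-law of $z^0,\dots,z^\tau$ and of the noise
between these points has a bounded density with respect to the free
walk. Uniformly, this density is
\[
\vartheta_t(z^0)\exp\Bigl(-\frac{\kappa|z_\perp^\tau|^2}{2(1-t)n}\Bigr)
+o(1)\,,
\]
where $\vartheta_t$ is bounded and does not depend on $n$.
\end{lemma}

\begin{proof}
(i) We bound $e^{\kappa n}\P(\cE\setminus\cG)$. The absence of cut
points contributes $\Psi(x)$, and leaving the ball contributes at most
$e^{-\eta\kappa n}$. By C2, an inner piece of diameter above $\ell$
requires a step of length at least $\ell/C$. By \eqref{e:tails} this
contributes at most $Cn^2\ell^{d-k}$. For an end piece we distinguish
whether the argument of $F^\pm$ has length above or below $\sqrt\ell$.
By \eqref{e:tails} and \eqref{e:sharp}, the contribution is at most
$C\ell^{(d-k)/2}+C\ell^de^{\kappa\sqrt\ell-\ell/C}$. The total is
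$O(n^{-4d})$, and Theorem \ref{t:OZ} gives (i).

(ii) By \eqref{e:product}, the density is
$f^-(1)\,(U*F^+)(x-z^\tau)/(e^{\kappa n}G(x))$. Now use \eqref{e:U},
\eqref{e:sigma}, Theorem \ref{t:OZ}, and the fact that $x$ and
$z^\tau-z^0$ belong to $\bbg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bridge}]
On $\cG$, the cluster is within Hausdorff distance $C\ell=o(\sqrt n)$ of
the polygon through $0,z^0,\dots,z^j,x$. For the free walk and any fixed
$z^0$, the rescaled polygon converges on $[0,t]$ to the graph of a
standard Brownian motion $\xi$. This follows from Donsker's theorem, the
law of large numbers and \eqref{e:sigma}. By Lemma \ref{l:walk}, its
$\P_n$-law converges to the probability measure whose density with
respect to Wiener measure is proportional to
$e^{-|\xi(t)|^2/(2(1-t))}$. This is the law of the Brownian bridge
restricted to $[0,t]$. The symmetry $y_1\mapsto n-y_1$ gives tightness
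on $[1-t,1]$ as well. Since $t<1$ is arbitrary, the theorem follows.
\end{proof}

For the last two theorems we must locate the noise that matters. If the
piece of a slab has diameter $\rho$, the \emph{core} of the slab
consists of the cubes of the slab within distance $\rho+2D$ of the
piece.

\begin{lemma}\label{l:flip}
Let $w\in\cG$, and let $c$ belong to no core. Replacing $w_c$ by $-w_c$
changes neither the trace of $\cC(0)$ nor the list $z^0,\dots,z^j$. In
particular, it preserves $\cG$ and the cores.
\end{lemma}

\begin{proof}
We have $|c-z^i|>D$ for every $i$. So C1 continues to hold at every
$z^i$ when $w_c$ is replaced by $tw_c$, $|t|\le1$. Let $b$ meet
$\cC(0)$, and let $r=\min_i|b_1-z_1^i|$. The cubes within distance $r$
of $b$ belong to a core. Thus, for all $t$, either $r<\Lambda$ or $b$ is
$r$-stable. By Lemma \ref{l:C1}(iv) and Lemma \ref{l:isotopy}(ii), the
trace is unchanged and every $z^i$ remains a cut point. Additional cut
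points could only make the pieces and cores smaller. We may therefore
apply the same argument to the reverse change of sign, and it shows that
there are none.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:over} and \ref{t:loc}]
Write $M=M_x$ and $T=T_x$. The variables $Y_c=W_c(1)$ are i.i.d.\
standard normal. Fix a bounded Lipschitz function $\varphi$ on $\bbr$,
put $\bar\varphi=\int_0^1\varphi$, and define
\[
s_c=\varphi(c_1/n)\one(|c|\le11n),\qquad
Z=\langle W,s\rangle=\sum_cs_cY_c\,.
\]
For a step $v$ of the free walk, let $\Theta$ and $\Theta^*$ be the sums
of $Y_c$ and of $|Y_c|$ over the core of its slab. The core lies in a
fixed ball of radius $C|v|$. Splitting at $|Y_c|=|v|$, we see that the
mean of $|v|\Theta^*$ is at most
\[
C\sum_v|v|^{d+1}\Bigl(|v|F(v)+e^{\kappa|v|}\,
\E\bigl[|Y_c|;|Y_c|>|v|\bigr]\Bigr)<\infty\,.
\]
Let $\lambda$ be the mean of $\Theta$ divided by $\mu$.

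\emph{Step 1: a law of large numbers for $Z$.} Fix $t_0>0$. We claim
that, uniformly over $1$-Lipschitz functions $\chi$ with
$0\le\chi\le t_0/n$,
\begin{equation}\label{e:LLN}
\E_n[\chi(M)Z]=\lambda\bar\varphi\,\E_n[n\chi(M)]+o(1)\,.
\end{equation}
For a random variable $\Xi$, Jensen's inequality gives
$\E_n\Xi\le\log(\E e^\Xi/G(x))$. Apply this to $\|W_c\|^2/C$ and to
$\frac14\sum_{|c|\le11n}(Y_c^2-8d\log n)^+$. For any random set $I$ of
at most $m$ cubes in $B(0,11n)$ we obtain
\begin{equation}\label{e:entropy}
\E_n\|W_c\|^2\le Cn,\qquad
\E_n\sum_{c\in I}Y_c^2\le C(n+m\log n)\,.
\end{equation}
In particular $\E_nZ^2\le Cn^{2d}\log n$, so by Lemma \ref{l:walk}(i)
the event $\cG^c$ contributes $o(1)$ to \eqref{e:LLN}. On $\cG$ write
$Z=Z_1+Z_2+Z_3$. Here $Z_1$ is the sum over the cores, $Z_2$ the sum
over the other cubes within distance $\ell$ of some piece, and $Z_3$ the
rest.

For a cube $c$ in $Z_3$, changing the sign of $W_c$ preserves the
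pieces, by Lemma \ref{l:flip}. Nearly optimal paths stay in the cubes of
the pieces, so $M$ changes by at most $C\|W_c\|\ell^{-\beta}$. The
change of sign preserves the law of $W$ and reverses $Y_c$. By
\eqref{e:entropy}, therefore,
$|\E_n[\chi(M)Z_3;\cG]|\le Cn^{d+1}\ell^{-\beta}\to0$.

By the same symmetry the terms of $Z_2\one_\cG$ are orthogonal. At most
$Cn\ell^d=Cn^{5/4}$ of them are nonzero, so \eqref{e:entropy} gives
$\E_n[Z_2^2;\cG]=o(n^2)$. Hence $\E_n[\chi(M)Z_2;\cG]\to0$.

It remains to show that $\E_n[|Z_1/n-\lambda\bar\varphi|;\cG]\to0$. Take
$t=1/2$ in Lemma \ref{l:walk}(ii). The $i$th inner slab contributes
$\varphi(z_1^i/n)\Theta_i+O(|z^i-z^{i-1}|\Theta_i^*/n)$ to $Z_1$. For
the free walk, the sum over $1\le i\le\tau$, divided by $n$, tends to
$\lambda\int_0^{1/2}\varphi$ by the strong law of large numbers. The
convergence holds in $L^1$ because $\tau\le n$, and it transfers to
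$\P_n$ on $\cG$ because the density is bounded. The reflection
$y_1\mapsto n-y_1$ handles the right half. Only the two end slabs are
omitted, and at most one slab is counted twice. Their cores have at most
$Cn^{1/4}$ cubes, so they contribute $o(n)$ in $L^1$, by
\eqref{e:entropy}. This proves \eqref{e:LLN}.

\emph{Step 2: $\lambda>0$.} Let $z\in\bbz^d$ with $0<z_1<n$ and
$|z|\le10n$. Let $s'_c=\one(|c-z|\le D)$ and
$Y=\langle W,s'\rangle/|s'|_2$. Condition on the part of $W$ orthogonal
to $s'$. By monotonicity, $\cE$ then takes the form $\{Y>\theta\}$ for
some $\theta\in[-\infty,\infty]$, and the conditional expectation of
$Y\one_\cE$ is $e^{-\theta^2/2}/\sqrt{2\pi}$. Suppose that $\cE$ holds
and that $z\in\cC(0)$ is a cut point. By C1 we have $|Y|\le C$, and
$X\le C$ on $z+\Delta$. Every connecting path meets $z+\Delta$, so
subtracting a fixed multiple of $s'$ destroys the connection. Hence
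$|\theta|\le C$. It follows that
\[
\E_nY\ge C^{-1}\,\P_n\bigl(z\text{ is a cut point in }\cC(0)\bigr)\,.
\]
By monotonicity again, $\E_nY_c\ge0$ for every $c$. Summing over $z$
gives
\[
\sum_{|c|\le11n}\E_nY_c\ge C^{-1}\E_n[j+1;\cG]\ge n/C\,,
\]
where the last step uses Lemma \ref{l:walk} and the law of large
numbers. By \eqref{e:LLN} with $\varphi\equiv1$ and $\chi\equiv1/n$, the
left side is $(\lambda+o(1))n$.

\emph{Step 3: integration by parts.} Let $\chi$ be smooth and bounded,
with bounded derivative and support in $(u,\infty)$. Differentiate
$\E\chi(M(X+\vep X_s))$ at $\vep=0$, using \eqref{e:deriv} on the one
hand and \eqref{e:CM} on the other. This gives
$\E_n[\chi'(M)X_s(T)]=\E_n[\chi(M)Z]$. By approximation the identity
extends to $\chi(y)=\min((y-u)^+,t/n)$, with
$\chi'=\one_{(u,u+t/n]}$. The function $X_s$ is bounded, and
$X_s(T)=\varphi(T_1/n)+o(1)$ on $\cG$. Put $H_n(t)=\P_n(n(M-u)>t)$. Then
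\eqref{e:LLN} becomes
\begin{equation}\label{e:final}
\E_n\bigl[\varphi(T_1/n);\,n(M-u)\le t\bigr]
=\lambda\bar\varphi\int_0^tH_n(t')\,dt'+o(1)\,,
\end{equation}
uniformly for $t\le t_0$. For $\varphi\equiv1$ this says that
$1-H_n(t)=\lambda\int_0^tH_n+o(1)$, and Gronwall's inequality yields
$H_n(t)\to e^{-\lambda t}$. This proves Theorem \ref{t:over}. For
general $\varphi$, the right side of \eqref{e:final} now tends to
$\bar\varphi\,(1-e^{-\lambda t})$. Since $T\in\cC(0)$, Theorem
\ref{t:bridge} shows that $T_\perp/n\to0$ in probability, and Theorem
\ref{t:loc} follows.
\end{proof}

\end{document}
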